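\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Ou}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Kb}{\overline{K}}

\title{The optimal constant in the Bombieri--Zannier height bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bombieri and Zannier determined, up to a factor of two, the limit inferior of the Weil height on the algebraic numbers which are totally $p$-adic for every $p$ in a finite set $S$. We remove this factor: the limit inferior is $\frac12\sum_{p\in S}\frac{\log p}{p}$, up to an absolutely bounded error. Thus their lower bound is asymptotically sharp. The result holds over any number field and for any prescribed local Galois extensions, and it remains true for algebraic integers. We also obtain the corresponding formula for the N\'eron--Tate height on an elliptic curve.
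\end{abstract}

\maketitle

\section{Introduction}

An algebraic number is called totally $p$-adic if its minimal polynomial splits over $\Q_p$. Its conjugates then fall into the $p+1$ residue classes of $\PP^1(\Q_p)$, so when the degree is large the discriminant is divisible by a high power of $p$. The height is therefore bounded below, and the contributions of different primes add up. Bombieri and Zannier \cite{BZ} made this precise, and gave examples showing that their bound has the right order of magnitude. An account can be found in chapter 4 of \cite{BG}. The examples and the bound are a factor of two apart, and our aim is to decide where in this range the truth lies.

We work in the following setting. Let $K$ be a number field and $S$ a finite nonempty set of finite places of $K$. For each $v\in S$, let $L_v/K_v$ be a finite Galois extension, with residue characteristic $p_v$, absolute ramification index $e_v$ and residue field of order $q_v$. Let $\LL$ be the field of algebraic numbers whose minimal polynomial over $K$ splits in every $L_v$, and let $\Ou_\LL$ be its ring of integers. Put
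$$
\Sigma=\sum_{v\in S}d_v\,\frac{\log p_v}{e_vq_v},\qquad\text{where } d_v=\frac{[K_v:\Q_{p_v}]}{[K:\Q]}.
$$
Write $h$ for the absolute logarithmic Weil height. For an infinite set $\mathcal A$ of algebraic numbers, let $\ell(\mathcal A)$ be the limit inferior of $h$ on $\mathcal A$, that is, the infimum of the real numbers $t$ such that $h(\alpha)\le t$ for infinitely many $\alpha\in\mathcal A$. The known estimates are
\begin{equation}\label{known}
\frac12\sum_{v\in S}d_v\frac{\log p_v}{e_v(q_v+1)}\ \le\ \ell(\LL)\ \le\ \ell(\Ou_\LL)\ \le\ \sum_{v\in S}d_v\frac{\log p_v}{e_v(q_v-1)}.
\end{equation}
They were proved in \cite{BZ} for $K=\Q$, the upper bound under the assumption $L_v=\Q_{p_v}$, and extended by Fili \cite{Fi}. Fili and Petsche \cite{FP} refined the lower bound by potential theory, and Checcoli and Fehm \cite{CF} made the upper bound effective. These refinements leave the two sides at $\frac12\Sigma+O(1)$ and $\Sigma+O(1)$.

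There is evidence in favor of the upper bound. Suppose $K=\Q$, $S=\{p\}$ and $L_p=\Q_p$. Applying the product formula to $\alpha^p-\alpha$ gives $h(\alpha)\ge\log(p/2)/(p+1)$ for all $\alpha\in\LL$ with $\alpha^p\neq\alpha$; see Pottmeyer \cite{Po}. So for a single large prime the upper bound is asymptotically correct, and the possibility has been raised \cite{Fi} that it is always the value of $\ell(\Ou_\LL)$. Our main result says that when $\Sigma$ is large, it is the lower bound which is correct.

\begin{theorem}\label{main-intro}
For all $K$, $S$ and $(L_v)_{v\in S}$ as above, we have
$$
\tfrac12\Sigma-\tfrac12\ \le\ \ell(\LL)\ \le\ \ell(\Ou_\LL)\ \le\ \tfrac12\Sigma+9 .
$$
\end{theorem}

The new assertion is the last inequality. See theorem \ref{main} for a more precise form, in which one can also restrict the residue classes of the conjugates and require the real places of $K$ to split.

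It follows that the factor $\frac12$ in (\ref{known}) cannot be replaced by any larger constant, even for algebraic integers. It also follows that the upper bound in (\ref{known}) is strict whenever $\Sigma>18$. We do not determine the exact value of $\ell(\LL)$ for any fixed $S$, and we have not tried to optimize the constant $9$. The case of one large prime shows that some error term is needed. The basic example, which follows from theorem \ref{main} and Mertens' estimate, is this:

\begin{corollary}
Let $x\ge 2$. On the algebraic numbers which are totally $p$-adic for every prime $p\le x$, the limit inferior of the height is $\frac12\log x+O(1)$. The same holds on the totally real algebraic integers among them.
\end{corollary}

Let us explain where the factor of two comes from. The constructions behind (\ref{known}) spread the conjugates of $\alpha$ evenly over $\Z_p$ for each $p\in S$. The norm of $\alpha$ is then so divisible that the height is at least about $\Sigma$. To do better, the conjugates must tend to avoid the residue class of $0$, and for the same reason they must tend to avoid the classes of all other algebraic numbers of small height. On the other hand, an uneven distribution makes the discriminant more divisible. So there are infinitely many competing conditions to satisfy.

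In section \ref{sec-weights}, we show that they can all be satisfied at a bounded cost. By convexity it is enough to treat one increasing chain of finite Galois-stable sets at a time. A set of $n$ points is controlled by its discriminant at the primes up to $n$, and it needs to be avoided at only half of the remaining primes, measured by their contribution to $\Sigma$. We avoid it at the upper half, where it occupies a very small proportion of the residue classes. This is the main new step.

The rest of the proof converts the resulting distribution into polynomials. In section \ref{sec-lattices}, we bound the covering radii of the associated lattices of polynomials. The argument is an explicit version, on the projective line, of Zhang's proof of the arithmetic Nakai--Moishezon criterion \cite{Zh}. The principle that the product formula is the only obstruction to prescribing a distribution of conjugates is due, in other settings, to Smith \cite{Sm} and Szachniewicz \cite{Sz}. In sections \ref{sec-local} and \ref{sec-global}, we construct split polynomials locally and patch them together, as in \cite{BZ}, \cite{CF} and Rumely's proof of the Fekete--Szeg\H{o} theorem with splitting conditions \cite{Ru}. We prove everything we need from these sources.

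Finally, we turn to an elliptic curve $E$ over $K$, with N\'eron--Tate height $\hat h$ relative to the divisor $(O)$. Baker and Petsche \cite{BP} proved lower bounds of Bombieri--Zannier type for $\hat h$. In section \ref{sec-elliptic}, we find the asymptotic value here too.

\begin{theorem}\label{elliptic-intro}
There is a constant $C_E$, depending only on $E/K$, such that for all $S$ and $(L_v)_{v\in S}$ we have
$$
\Big|\liminf_{P\in E(\LL)}\hat h(P)-\tfrac12\Sigma\Big|\le C_E.
$$
\end{theorem}

\section{Notation}

In addition to $K$, $S$, $L_v$, $p_v$, $e_v$ and $q_v$, the following data will be fixed. In the first two lines $v$ is any place of $K$, and in the others $v\in S$.
\begin{align*}
|\cdot|_v &= \text{the absolute value on $\Kb_v$ extending the usual one on $\Q_v$}\\
d_v &= [K_v:\Q_v]/[K:\Q]\\
k_v &= \text{the residue field of $L_v$}\\
G_v &= \mathrm{Gal}(L_v/K_v)\\
\lambda_v &= (\log p_v)/e_v,\text{ so that $|\pi|_v=e^{-\lambda_v}$ for a uniformizer $\pi$ of $L_v$}\\
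A_v &= \text{a nonempty $G_v$-stable subset of $k_v$}\\
N_v &= \text{the cardinality of $A_v$}\\
\kappa &= \text{a real number $\ge1$ such that $N_v\ge q_v/\kappa$ for all $v\in S$}\\
w_v &= d_v\lambda_v/N_v\\
\Sigma_A &= \textstyle\sum_{v\in S}w_v\\
S_1 &= \{v\in S: q_v=p_v\}
\end{align*}
For theorem \ref{main-intro} one takes $A_v=k_v$ and $\kappa=1$, so that $\Sigma_A=\Sigma$. When $v\in S_1$, we identify $A_v$ with a set of integers between $0$ and $p_v-1$. The sum of the $d_v$ over the places above any one place of $\Q$ is $1$.

We fix an embedding $\Kb\to\Kb_v$ for each $v$, and conjugates are always taken over $K$. A \emph{stable set} is a finite nonempty subset $Z\subset\Kb$ which is closed under conjugation. Its total height is
$$
h(Z)=\sum_{z\in Z}h(z)=\sum_v d_v\sum_{z\in Z}\log^+|z|_v .
$$
The letter $p$ denotes a prime number. We will use the following standard estimates, the first two of which are due to Mertens and Chebyshev and hold for all $x\geq 1$:
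\begin{equation}\label{primes}
\Big|\sum_{p\le x}\frac{\log p}{p}-\log x\Big|\le2,\qquad
\sum_{p\le x}\log p\le x\log4,\qquad
\sum_p\frac{\log p}{p(p-1)}<1 .
\end{equation}

\section{Heights and discriminants}

Here we recall Mahler's inequality \cite{Ma} and the lower bound of \cite{BZ}, in the forms we will use. For a stable set $Z$ and a place $v$, put
$$
\Delta_v(Z)=\sum_{z\ne z'}\log\frac{\max(1,|z|_v)\max(1,|z'|_v)}{|z-z'|_v},
$$
where the sum is over ordered pairs of distinct elements of $Z$. If $v$ is finite, every term is nonnegative.

\begin{lemma}\label{mahler}
If $Z$ is a stable set with $n$ elements, then
$$
\sum_{v\nmid\infty}d_v\Delta_v(Z)\le n\log n+2n\,h(Z).
$$
\end{lemma}
\begin{proof}
By the product formula, the sum over all places is $2(n-1)h(Z)$. For archimedean $v$, Hadamard's inequality for the Vandermonde determinant gives $\Delta_v(Z)\ge-n\log n$.
\end{proof}

\begin{proposition}\label{lower}
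For each $v\in S$, let $B_v$ be a nonempty subset of $\PP^1(k_v)$. Let $\mathcal A\subset\LL$ be an infinite set such that, for each $v\in S$, all conjugates of elements of $\mathcal A$ reduce into $B_v$. Then
$$
\ell(\mathcal A)\ge\frac12\sum_{v\in S}\frac{d_v\lambda_v}{|B_v|}.
$$
\end{proposition}
\begin{proof}
Let $Z$ be the set of conjugates of some $\alpha\in\mathcal A$, and put $n=|Z|$. By the Cauchy--Schwarz inequality, at least $n^2/|B_v|-n$ ordered pairs of distinct elements of $Z$ have the same reduction at $v$. Each such pair contributes at least $\lambda_v$ to $\Delta_v(Z)$. Lemma \ref{mahler} then gives
$$
\sum_{v\in S}d_v\lambda_v\Big(\frac1{|B_v|}-\frac1n\Big)\le\frac{\log n}{n}+2h(\alpha).
$$
By Northcott's theorem, $n$ is unbounded on any infinite set of bounded height. The result follows.
\end{proof}

\section{Weights on residue classes}\label{sec-weights}

In this section we decide what proportion of the conjugates is to lie in each residue class. Only the places in $S_1$ require a choice.

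\subsection{Admissible weights}
For each prime $p$, put
$$
w(p)=\sum_{v\in S_1,\ v\mid p}w_v,\qquad t(p)=\sum_{p'\ge p}w(p').
$$
Thus $w(p)\le\kappa(\log p)/p$. For $v\in S_1$, put $\eta_v=\exp(-t(p_v)/\kappa)\le 1$. The intervals $(t(p)-w(p),t(p)]$ are disjoint, and so
\begin{equation}\label{eta}
\sum_{v\in S_1}w_v\eta_v\le\int_0^\infty e^{-t/\kappa}\,dt=\kappa .
\end{equation}
Let $\cM$ be the set of families $\mu=(\mu_{v,a})$ of real numbers, indexed by $v\in S_1$ and $a\in A_v$, such that
$$
0\le\mu_{v,a}\le\frac{1+\eta_v}{N_v},\qquad\sum_{a\in A_v}\mu_{v,a}=1 .
$$
It is nonempty, compact and convex. (If $S_1$ is empty, it is a point.) Define
\begin{equation}\label{def-c}
c=\tfrac12\Sigma_A+\kappa(5+\log\kappa).
\end{equation}
By (\ref{eta}), every $\mu\in\cM$ satisfies
\begin{equation}\label{energy}
I(\mu):=\sum_{v\in S_1}d_v\lambda_v\sum_{a}\mu_{v,a}^2\le\sum_{v\in S_1}w_v(1+\eta_v)<2c .
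\end{equation}

We measure the proximity of a point $z\in\Kb_v$ to the class $a$ by
$$
\psi_{v,a}(z)=\min\big(\lambda_v,\ \log^+|z-a|_v^{-1}\big),
$$
and the proximity of a stable set $Z$ to $\mu$ by
$$
\Psi(\mu,Z)=\sum_{v\in S_1}\Psi_v(\mu,Z),\qquad
\Psi_v(\mu,Z)=d_v\sum_{z\in Z}\sum_{a\in A_v}\mu_{v,a}\psi_{v,a}(z).
$$

\begin{lemma}\label{two-bounds}
Let $\mu\in\cM$, let $v\in S_1$, and let $Z$ be a stable set with $n$ elements. Then
\begin{enumerate}
\item $\Psi_v(\mu,Z)\le n\,w_v(1+\eta_v)$;
\item $\Psi_v(\mu,Z)\le \dfrac n2w_v(1+\eta_v)+\dfrac{d_v\Delta_v(Z)}{2n}+\dfrac{d_v\lambda_v}2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0<s\le\lambda_v$, let $n_a(s)$ be the number of $z\in Z$ with $|z-a|_v\le e^{-s}$. These discs are disjoint for different $a$, so $\sum_an_a(s)\le n$. We have
$$
\Psi_v(\mu,Z)=d_v\int_0^{\lambda_v}\sum_a\mu_{v,a}n_a(s)\,ds ,
$$
which gives (1). For (2), use the inequality
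$$
\mu_{v,a}n_a(s)\le\frac n2\mu_{v,a}^2+\frac{n_a(s)(n_a(s)-1)}{2n}+\frac{n_a(s)}{2n}.
$$
We have $\sum_a\mu_{v,a}^2\le(1+\eta_v)/N_v$. Also $\sum_an_a(s)(n_a(s)-1)$ is at most the number of ordered pairs of distinct $v$-integral elements of $Z$ at distance at most $e^{-s}$. The integral of this number over $s>0$ is at most $\Delta_v(Z)$.
\end{proof}

\subsection{The choice of weights}

\begin{proposition}\label{chain}
Let $Z_1\subset\dots\subset Z_m$ be stable sets. Then there exists $\mu\in\cM$ such that $\Psi(\mu,Z_i)\le h(Z_i)+c|Z_i|$ for all $i$.
\end{proposition}
\begin{proof}
For $v\in S_1$, let $Y_v$ be the largest member of the chain having at most $\eta_vN_v/2$ elements, or the empty set if there is none. Let $A'_v$ be the set of $a\in A_v$ such that $|z-a|_v\ge1$ for all $z\in Y_v$. Each $z$ excludes at most one $a$, and so
$$
|A'_v|\ge N_v(1-\eta_v/2)\ge N_v/(1+\eta_v).
$$
Put $\mu_{v,a}=1/|A'_v|$ for $a\in A'_v$, and $\mu_{v,a}=0$ otherwise. Then $\mu\in\cM$.

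Let $Z$ be a member of the chain, and put $n=|Z|$. First consider the places with $p_v\le n$. By lemma \ref{two-bounds}(2), lemma \ref{mahler} and (\ref{primes}), we have
\begin{align}
\sum_{p_v\le n}\Psi_v(\mu,Z)
&\le\frac n2\sum_{p_v\le n}w_v(1+\eta_v)+h(Z)+\frac12\log n+n\log 2\nonumber\\
&\le h(Z)+n\Big(\frac12\sum_{p\le n}w(p)+\sum_{p_v\le n}w_v\eta_v+1\Big).\label{small}
\end{align}
Here and below, $v$ runs over places in $S_1$.

For the remaining places, we claim that
\begin{equation}\label{large}
\sum_{p_v>n}\Psi_v(\mu,Z)\le n\Big(\frac12\sum_{p>n}w(p)+\sum_{p_v>n}w_v\eta_v+\kappa(3+\log\kappa)\Big).
\end{equation}
We may assume that the left side is nonzero. Among the places with $\Psi_v(\mu,Z)\ne0$, choose one whose residue characteristic $r=p_v$ is as large as possible. Thus $r>n$. We have $Z\not\subset Y_v$, and since the sets form a chain, this means that $n>\eta_vN_v/2$. As $N_v\ge r/\kappa$, we obtain
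$$
\log(r/n)\le t(r)/\kappa+\log2\kappa .
$$
Put $u=\sum_{n<p\le r}w(p)$. Mertens' estimate gives
$$
u\le\kappa\big(\log(r/n)+4\big)\le t(r)+\kappa(4+\log2\kappa).
$$
On the other hand, $u+t(r)=w(r)+\sum_{p>n}w(p)$, and $w(r)\le\kappa$. Therefore
$$
2u\le\sum_{p>n}w(p)+\kappa(5+\log2\kappa)\le\sum_{p>n}w(p)+2\kappa(3+\log\kappa).
$$
Now (\ref{large}) follows from lemma \ref{two-bounds}(1), applied to the places with $n<p_v\le r$. Adding (\ref{small}) and (\ref{large}), and using (\ref{eta}) and $\kappa\ge1$, completes the proof.
\end{proof}

\begin{theorem}\label{weights}
There exists $\mu\in\cM$ such that every stable set $Z$ satisfies
$$
\Psi(\mu,Z)\le h(Z)+c|Z| .
$$
\end{theorem}
\begin{proof}
Both sides are additive under disjoint unions, so it is enough to consider Galois orbits. Since $\cM$ is compact, it is even enough to satisfy the inequality for finitely many distinct orbits $O_1,\dots,O_m$. Consider the affine functions
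$$
F_i(\mu)=h(O_i)+c|O_i|-\Psi(\mu,O_i).
$$
Suppose that they are nowhere simultaneously nonnegative on $\cM$. Then the image of $\cM$ under $(F_1,\dots,F_m)$ is a compact convex set disjoint from $\R_{\ge0}^m$. A separating hyperplane gives $y_1,\dots,y_m\ge0$ such that $\sum_iy_iF_i<0$ on all of $\cM$. Reorder the orbits so that $y_1\ge\dots\ge y_m$, and put $y_{m+1}=0$. Then
$$
\sum_iy_iF_i=\sum_j(y_j-y_{j+1})(F_1+\dots+F_j).
$$
Proposition \ref{chain}, applied to the sets $Z_j=O_1\cup\dots\cup O_j$, gives a point of $\cM$ at which every term on the right is nonnegative. This is a contradiction.
\end{proof}

We fix such a $\mu$ from now on. In the next three sections, constants denoted by $C$ and implied constants may depend on all the fixed data, but never on $n$.

\section{Lattices of polynomials}\label{sec-lattices}

Let $V_n$ be the space of polynomials in $K[x]$ of degree at most $n$. For $v\in S_1$ and $a\in A_v$, we have the multiplicative norm
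$$
\Big|\sum_ib_i(x-a)^i\Big|_{v,a}=\max_i|b_i|_v\,e^{-i\lambda_v}
$$
on $K_v[x]$. For each finite place $v$, let $\Lambda_{n,v}$ be the module of polynomials $Q\in\Ou_{K_v}[x]$ of degree at most $n$ which, in case $v\in S_1$, also satisfy
$$
|Q|_{v,a}\le e^{-n\lambda_v\mu_{v,a}}\qquad\text{for all }a\in A_v .
$$
These modules are the completions of a unique $\Ou_K$-lattice $\Lambda_n\subset V_n$. We give the real vector space $V_n\otimes_\Q\R=\prod_{v\mid\infty}V_n\otimes_KK_v$ the norm
$$
\|Q\|_n=e^{-cn}\max_{v\mid\infty}\ \max_{z\in\mathbb{C},\,|z|=1}|Q_v(z)| .
$$
Then $\Lambda_m\Lambda_n\subset\Lambda_{m+n}$ and $\|PQ\|_{m+n}\le\|P\|_m\|Q\|_n$.

The \emph{covering radius} of a full lattice in a finite-dimensional normed space is the largest distance from a point of the space to the lattice. If $U$ is a subspace spanned by lattice vectors, then the covering radius of $\Lambda$ is at most that of $\Lambda\cap U$ plus that of the image of $\Lambda$ in the quotient by $U$, taken with the quotient norm. We write $\rho_n$ for the covering radius of $\Lambda_n$.

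\begin{lemma}\label{small-section}
For some $m\ge1$, there is a nonzero $s\in\Lambda_m$ with $\|s\|_m\le1$.
\end{lemma}
\begin{proof}
For $y\ge0$, the ideal $\{b:|b|_v\le e^{-y}\}$ has index at most $(p_ve^{y})^{[K_v:\Q_v]}$ in $\Ou_{K_v}$. The condition at $(v,a)$ says that $b_i$ lies in this ideal, with $y=(n\mu_{v,a}-i)\lambda_v$, for each $i<n\mu_{v,a}$. Summing over $i$, $a$ and $v$, we find
$$
\log\,[\,V_n\cap\Ou_K[x]:\Lambda_n\,]\le[K:\Q]\big(\tfrac12I(\mu)n^2+O(n)\big).
$$
Fix a $\Z$-basis of $\Ou_K$. The lattices above have rank $[K:\Q](n+1)$ over $\Z$. So by the pigeonhole principle, $\Lambda_n$ contains a nonzero polynomial whose coefficients have coordinates $O(e^{nI(\mu)/2})$ in this basis. By (\ref{energy}), its norm is at most $1$ when $n$ is large.
\end{proof}

\begin{lemma}\label{quotients}
In each of the following quotients of $V_n$, the image of $\Lambda_n$ has covering radius $O(1)$ as $n\to\infty$:
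\begin{enumerate}
\item $V_n/V_{n-1}$;
\item $V_n/PV_{n-d}$, where $P\in K[x]$ is a fixed irreducible polynomial of degree $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): Identify the quotient with $K$ by taking the coefficient of $x^n$. For $v\in S_1$, the polynomial
$$
p_v\,x^{j}\prod_a(x-a)^{\lfloor n\mu_{v,a}\rfloor},
$$
with $j\geq 0$ chosen to make the degree $n$, lies in $\Lambda_{n,v}$. So the image of $\Lambda_n$ contains the fixed lattice $(\prod_{v\in S_1}p_v)\Ou_K$. The claim follows because $\|x^n\|_n\le1$.

(2): Let $\beta$ be a root of $P$. Identify the quotient with $F=K(\beta)$ by evaluation at $\beta$. For a place $u$ of $F$ above $v$, put
$$
R_u=\begin{cases}
\prod_a\max\big(|\beta-a|_u,\,e^{-\lambda_v}\big)^{\mu_{v,a}},&\text{if }v\in S_1,\\
\max(1,|\beta|_u),&\text{otherwise.}
\end{cases}
$$
In the first case, $\log R_u=\log^+|z|_v-\sum_a\mu_{v,a}\psi_{v,a}(z)$, where $z\in\Kb_v$ is any root of $P$ corresponding to $u$. So if $Z$ is the set of roots of $P$, theorem \ref{weights} gives
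\begin{equation}\label{positive}
\sum_u\frac{[F_u:\Q_u]}{[F:\Q]}\log R_u=\frac{h(Z)-\Psi(\mu,Z)}{d}\ge-c .
\end{equation}

Put $k=n-d$. For each $u$, we define a polynomial $T_u\in\Z[x]$ of degree at most $k$. If $v\notin S_1$, let $T_u$ be $1$ when $|\beta|_u\le1$, and $x^k$ otherwise. If $v\in S_1$, let $T_u=p_v\prod_aT_{u,a}$, where
$$
T_{u,a}=\begin{cases}
(x-a)^{\lfloor k\mu_{v,a}\rfloor},&\text{if }|\beta-a|_u\ge e^{-\lambda_v},\\
p_v^{\lfloor k\mu_{v,a}/e_v\rfloor},&\text{otherwise.}
\end{cases}
$$
In all cases $|T_u(\beta)|_u\ge C^{-1}R_u^n$. If $v$ is finite, then $T_u\in\Lambda_{k,v}$; for $v\in S_1$ this is because $|p_vT_{u,a}|_{v,a}\le e^{-k\lambda_v\mu_{v,a}}$.

Evaluation at $\beta$ is an isomorphism from $V_{d-1}\otimes_KK_v$ to $\prod_{u\mid v}F_u$, and it does not depend on $n$. Given $z=(z_u)$ in this product, let $H_u$ be the polynomial corresponding to the element with component $z_u/T_u(\beta)$ at $u$ and $0$ elsewhere. Then $\sum_uT_uH_u$ has degree at most $n$ and maps to $z$, and the coefficients of $H_u$ have absolute value $O(|z_u|_uR_u^{-n})$.

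We use this lifting twice. At the archimedean places, it shows that the quotient norm of any $z\in F\otimes_\Q\R$ is at most
\begin{equation}\label{qnorm}
C\max_{u\mid\infty}\ |z_u|_u\,e^{-cn}R_u^{-n}.
\end{equation}
At the finite places, consider the fractional ideal
$$
\mathfrak a_n=\{z\in F:|z|_u\le R_u^n\text{ for all finite }u\}.
$$
For all but finitely many finite $v$, we have $v\notin S_1$ and $\Ou_{K_v}[\beta]=\prod_{u\mid v}\Ou_{F_u}$, and then the image of $\Lambda_{n,v}$ is the completion of $\mathfrak a_n$. Applying the lifting at the remaining finite places, we obtain an integer $b\ge1$, independent of $n$, such that the image of $\Lambda_n$ contains $b\mathfrak a_n$.

By (\ref{positive}), the norm of the ideal $\mathfrak a_n$ is at most
$$
C\prod_{u\nmid\infty}R_u^{-n[F_u:\Q_u]}\le C\prod_{u\mid\infty}\big(e^{cn}R_u^n\big)^{[F_u:\R]} .
$$
Minkowski's theorem therefore gives a nonzero $\xi\in\mathfrak a_n$ with $|\xi|_u=O(e^{cn}R_u^n)$ for all $u\mid\infty$. By (\ref{qnorm}), the lattice $b\xi\Ou_F$ has a $\Z$-basis of bounded quotient norm. It is contained in the image of $\Lambda_n$, and the claim follows.
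\end{proof}

\begin{theorem}\label{covering}
We have $\rho_n=O(n)$.
\end{theorem}
\begin{proof}
Take $s\in\Lambda_m$ as in lemma \ref{small-section}. Write $s$ as a constant times $P_1\cdots P_r$, and write $m=m_1+\dots+m_r$, where for each $i$ either $P_i$ is irreducible of degree $m_i$, or $P_i=1$ and $m_i=1$. Put $j_i=m_1+\dots+m_i$. For $0\le i\le r$, fix a nonzero constant multiple $s_i$ of $P_1\cdots P_i$ which lies in $\Lambda_{j_i}$. For large $n$, the subspaces $U_i=s_iV_{n-j_i}$ form a filtration
$$
V_n=U_0\supset U_1\supset\dots\supset U_r=sV_{n-m}.
$$
Multiplication by $s_{i-1}$ takes $\Lambda_{n-j_{i-1}}$ into $\Lambda_n\cap U_{i-1}$, increases norms by at most a constant factor, and induces an isomorphism
$$
V_{n-j_{i-1}}/P_iV_{n-j_i}\longrightarrow U_{i-1}/U_i .
$$
So by lemma \ref{quotients}, the image of $\Lambda_n\cap U_{i-1}$ in $U_{i-1}/U_i$ has covering radius $O(1)$. Finally, $\Lambda_n\cap U_r$ contains $s\Lambda_{n-m}$, whose covering radius is at most $\rho_{n-m}$ because $\|s\|_m\le1$. Thus $\rho_n\le\rho_{n-m}+O(1)$.
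\end{proof}

\section{Split polynomials over local fields}\label{sec-local}

For $v\in S\setminus S_1$ and $a\in A_v$, put $\mu_{v,a}=1/N_v$. Then $a\mapsto\mu_{v,a}$ is $G_v$-invariant for every $v\in S$. Let $n$ run through the multiples of $\prod_{v\in S}|G_v|$, and define
$$
M_n=\prod_p p^{\nu_p},\qquad \nu_p=\Big\lceil\frac{2\kappa n}{p(p-1)}+\sqrt n\,\Big\rceil ,
$$
where the product is over the primes below $S$. By (\ref{primes}), for large $n$ we have
\begin{equation}\label{size-M}
\log M_n\le2\kappa n .
\end{equation}
In this section we fix $v\in S$ and omit it from the notation where possible. Let $\pi$ be a uniformizer of $L$.

\begin{lemma}\label{nodes}
For large $n$, there is a $G$-stable set $X\subset\Ou_L$ of $n$ elements, all reducing into $A$, such that
\begin{enumerate}
\item $|r-r'|\ge n^{-C}$ for distinct $r,r'\in X$;
\item if $r\in X$ reduces to $a$, then
$$
\sum_{r'\in X,\ r'\ne r}\log|r-r'|\ge-n\lambda\mu_a\frac{q}{q-1}-O(\log n).
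$$
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\gamma=|G|$. Choose integers $n_a\ge0$ with sum $n/\gamma$ and with $n_a\le n\mu_a/\gamma+1$. Expanding integers in base $q$, and replacing $q$ by $\pi$ and the digits by representatives of $k$, we obtain a sequence $u_0,u_1,\dots$ in $\Ou_L$ such that $u_i\equiv u_{i'}\bmod\pi^l$ if and only if $q^l\mid i-i'$. Let $Y$ consist of the elements $\tilde a+\pi u_i$ for $a\in A$ and $0\le i<n_a$, where $\tilde a$ is a lift of $a$. For each $l\ge1$, a class modulo $\pi^l$ lying above $a$ contains at most
\begin{equation}\label{count}
\frac{n\mu_a}{\gamma q^{l-1}}+2
\end{equation}
elements of $Y$. Moreover, the elements of $Y$ are distinct modulo $\pi^j$, where $j=\lceil\log_2n\rceil+1$.

Fix a nonzero $\theta\in\Ou_L$ generating $L$ over $K_v$. We will replace each $y\in Y$ by $r_y=y+ip^j\theta$ for some integer $0\le i\le n$. This preserves the bound (\ref{count}): for $l\le j$ the classes do not change, and for $l>j$ each class contains at most one element. Let $\delta$ be $p^{-j}n^{-1}$ times the least of $|\theta|$ and the numbers $|\theta-\sigma\theta|$ with $1\neq\sigma\in G$. Then $\delta\ge n^{-C}$. We choose the $r_y$ one after another, subject to
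$$
|r_y-\sigma r_y|\ge\delta\quad(\sigma\ne1),\qquad
|r_y-\sigma r_{y'}|\ge\delta\quad(\sigma\in G,\ y'\text{ already treated}).
$$
Two distinct values $i,i'$ satisfy $|i-i'|\ge1/n$, so each of these conditions fails for at most one $i$. There are fewer than $n$ conditions, and hence the choice is possible.

Put $X=\{\sigma r_y:\sigma\in G,\ y\in Y\}$. It has $n$ elements and satisfies (1). By (\ref{count}) and the invariance of $\mu$, a class modulo $\pi^l$ above $a$ contains at most $n\mu_a/q^{l-1}+2\gamma$ elements of $X$. The sum in (2) equals
$$
-\lambda\sum_{l\ge1}\#\{r'\in X:r'\ne r,\ r'\equiv r\bmod\pi^l\},
$$
and by (1), only $O(\log n)$ of these terms are nonzero. This gives (2).
\end{proof}

\begin{proposition}\label{local}
For large $n$, there is a monic polynomial $g_v\in\Ou_{K_v}[x]$ of degree $n$ with the following property. For every $H\in M_n\Lambda_{n-1,v}$, the polynomial $g_v+H$ has $n$ distinct roots in $\Ou_{L_v}$, all reducing into $A_v$.
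\end{proposition}
\begin{proof}
Put $g=\prod_{r\in X}(x-r)$, with $X$ as in lemma \ref{nodes}. Choose a positive power $\varepsilon$ of $\pi$ such that $|\varepsilon|$ is smaller than all distances between distinct elements of $X$, and $\log|\varepsilon|=O(\log n)$. Let $r\in X$ have reduction $a$. In $\Ou_L[y]$, we have
$$
\frac{g(r+\varepsilon y)}{\varepsilon g'(r)}=y\prod_{r'\ne r}\Big(1+\frac{\varepsilon y}{r-r'}\Big)\equiv y\bmod\pi .
$$
We claim that the coefficients of $H(r+\varepsilon y)/(\varepsilon g'(r))$ have absolute value less than $1$.

Suppose $v\in S_1$. The coefficients of $r-a+\varepsilon y$ are divisible by $\pi$, so those of $H(r+\varepsilon y)$ have absolute value at most $|H|_{v,a}\le|M_n|e^{-(n-1)\lambda\mu_a}$. By lemma \ref{nodes}(2), the coefficients in the claim have absolute value at most
\begin{equation}\label{error}
|M_n|\,e^{n\tau+O(\log n)},
\end{equation}
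where $\tau=\lambda\mu_a/(q-1)$. Here $q=p$ and $\mu_a\le2\kappa/p$.

Now suppose $v\notin S_1$. Then the coefficients of $H(r+\varepsilon y)$ have absolute value at most $|M_n|$, and we obtain (\ref{error}) with $\tau=\lambda\mu_aq/(q-1)$. Here $q\ge p^2$ and $\mu_a\le\kappa/q$.

In both cases $\tau\le2\kappa(\log p)/(p(p-1))$. So (\ref{error}) is at most $p^{-\sqrt n}n^{O(1)}$, which proves the claim. By Hensel's lemma, $g+H$ has a root in each of the $n$ disjoint discs $r+\varepsilon\Ou_L$.
\end{proof}

\section{Algebraic integers of small height}\label{sec-global}

We can now prove the precise form of the upper bound.

\begin{theorem}\label{main}
There are infinitely many algebraic integers $\alpha$ such that
\begin{enumerate}
\item for each $v\in S$, all conjugates of $\alpha$ lie in $\Ou_{L_v}$ and reduce into $A_v$;
\item at each real place of $K$, all conjugates of $\alpha$ are real;
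\item $h(\alpha)\le\frac12\Sigma_A+\kappa(9+\log\kappa)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $n$ be a large multiple of $\prod_{v\in S}|G_v|$, and put
$$
R=M_ne^{cn}(1+\rho_{n-1}).
$$
By theorem \ref{covering} and (\ref{size-M}), we have $\log R\le(c+2\kappa)n+O(\log n)$.

Let $D_k$ be the Chebyshev polynomial defined by $D_k(2\cos t)=2\cos kt$. It is monic of degree $k$ for $k\geq 1$, and the recursion $D_{k+1}=xD_k-D_{k-1}$ gives $|D_k|\le2^{k+1}$ on the unit circle. Put
$$
g_\infty=(x-2^nR)\,D_{n-1}(x)\in\R[x].
$$
Take $g_v$ as in proposition \ref{local}. By the Chinese remainder theorem, there is a monic $f_0\in\Ou_K[x]$ of degree $n$ with $f_0-g_v\in M_n\Lambda_{n-1,v}$ for all $v\in S$. Choose $Q\in\Lambda_{n-1}$ at distance at most $\rho_{n-1}$ from the element $(g_\infty-f_0)/M_n$ of $V_{n-1}\otimes_\Q\R$, and put
$$
f=f_0+M_nQ .
$$
Then $f\in\Ou_K[x]$ is monic of degree $n$. By proposition \ref{local}, its roots are distinct and satisfy (1).

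At each archimedean place, $f-g_\infty$ has degree at most $n-1$ and is bounded by $R$ on the unit circle. By the maximum principle, it is bounded by $2^{n-1}R$ on $[-2,2]$. At the $n$ points $2\cos(i\pi/(n-1))$, for $0\le i\le n-1$, the values of $g_\infty$ alternate in sign and have absolute value at least $2(2^nR-2)>2^{n-1}R$. So at a real place, $f$ has $n-1$ roots in $(-2,2)$, and its last root must then be real too. This proves (2).

At each archimedean place, $f$ is bounded on the unit circle by $(2^nR+1)2^n+R\le3\cdot4^nR$. By Jensen's formula, the heights of the roots of $f$ add up to at most $\log(3\cdot4^nR)$. Their average is therefore at most $c+2\kappa+\log4+o(1)$.

Put $c'=c+2\kappa+2$, and suppose that only finitely many algebraic integers satisfying (1) and (2) have height at most $c'$. Since the $n$ roots of $f$ are distinct and heights are nonnegative, the average would be at least $c'-o(1)$. This is impossible, as $\log4<2$. Finally, by (\ref{def-c}), the number $c'$ is at most the bound in (3).
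\end{proof}

\begin{proof}[Proof of theorem \ref{main-intro}]
The upper bound is theorem \ref{main} with $A_v=k_v$ and $\kappa=1$. The lower bound follows from proposition \ref{lower} with $B_v=\PP^1(k_v)$, because
$$
\sum_{v\in S}d_v\lambda_v\Big(\frac1{q_v}-\frac1{q_v+1}\Big)\le\sum_p\frac{\log p}{p(p+1)}<1 .
$$
\end{proof}

\section{The case of elliptic curves}\label{sec-elliptic}

A point of an elliptic curve is rational over $L_v$ only for about half of the possible residue classes of its abscissa. This doubles the limit inferior of the height of the abscissa, and passing to the N\'eron--Tate height halves it again.

\begin{proof}[Proof of theorem \ref{elliptic-intro}]
Implied constants now depend only on $E/K$. Choose an equation $y^2=x^3+ax+b$ for $E$ with $a,b\in\Ou_K$. Let $m$ be a positive integer divisible by $8$, by $4a^3+27b^2$ and by all primes less than $100$. The substitution $x=(1+mz)/m^2$, $y=y_1/m^3$ gives the equation
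$$
y_1^2=F(z),\qquad F(z)=(1+mz)^3+am^4(1+mz)+bm^6,
$$
and we have
\begin{equation}\label{compare}
\hat h(P)=\tfrac12h(z(P))+O(1).
\end{equation}

If $v\in S$ divides $m$, put $A_v=k_v$ and $B_v=\PP^1(k_v)$. For $z\in\Ou_{L_v}$, we have $F(z)\equiv1\bmod4p_v$, so $F(z)$ is a square in $L_v$. These places contribute $O(1)$ to each of the sums below.

If $v\in S$ does not divide $m$, then the equation has good reduction at $v$, and $q_v>100$. Let $A_v$ be the set of elements of $k_v$ at which the reduction of $F$ is a nonzero square. It is $G_v$-stable, and $F(z)$ is a square in $L_v$ whenever $z\in\Ou_{L_v}$ reduces into $A_v$. Let $B_v$ consist of $A_v$, the zeros of the reduction of $F$ in $k_v$, and $\infty$. Then $z(P)$ reduces into $B_v$ for all $P\in E(L_v)$. By Hasse's bound, both $|A_v|$ and $|B_v|$ differ from $q_v/2$ by at most $2\sqrt{q_v}$. So we may take $\kappa=4$, and both $1/|A_v|$ and $1/|B_v|$ are $2/q_v+O(q_v^{-3/2})$.

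Since $\sum_pp^{-3/2}\log p$ converges, we obtain
$$
\Sigma_A=2\Sigma+O(1),\qquad\sum_{v\in S}\frac{d_v\lambda_v}{|B_v|}=2\Sigma+O(1).
$$
Theorem \ref{main} now gives infinitely many $\alpha\in\Ou_\LL$ with $h(\alpha)\le\Sigma+O(1)$ such that every conjugate of $F(\alpha)$ is a square in every $L_v$. Each of them is $z(P)$ for some $P\in E(\LL)$. In the other direction, proposition \ref{lower} shows that the limit inferior of $h(z(P))$ on $E(\LL)$ is at least $\Sigma-O(1)$. The theorem follows from (\ref{compare}).
\end{proof}

\end{document}
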